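\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\T{\mathbb{T}}\def\Z{\mathbb{Z}}\def\CC{\mathbb{C}}
\def\K{\mathcal{K}}\def\PP{\mathcal{P}}\def\d{\mathrm{d}}
\def\eps{\varepsilon}\def\wt{\widetilde}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arcosh}{arcosh}
\allowdisplaybreaks

\begin{document}

\title[Rough solutions of KdV at large times]{The complexity of computing rough solutions\\ of the KdV equation at large times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a fully discrete method for the periodic Korteweg--de Vries (KdV) equation whose cost is polylogarithmic in the final time and almost linear in the number of Fourier modes. For initial values with $N$ modes in any compact subset of $H^{-1}$, it computes the solution at time $t$ to accuracy $\eps$ in $O(N\log^7(N(2+|t|)/\eps))$ operations. The method replaces the KdV flow on $[0,t]$ by a nonstiff commuting flow on $[0,1]$ with the same end point. For data in $H^s$, with any $s>-1$, its error in $H^{-1}$ is $O(N^{-1-s}+|t|N^{-2-2s})$, and we prove that no method based on $N$ linear measurements of the data can improve either term. The cost of solving the KdV equation is therefore $\eps^{-1/(1+s)}+(|t|/\eps)^{1/(2+2s)}$, up to a logarithmic factor.
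\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries equation on the torus $\T=\R/\Z$,
\begin{equation}\label{eq:kdv}
\partial_tu+\partial_x^3u=3\partial_x(u^2),\qquad u(0)=\phi,
\end{equation}
is a standard test of how far numerical analysis can follow the theory of nonlinear dispersive waves. Its solutions exist for very rough data and for all time. This article determines how expensive it is to compute them.

The well-posedness theory is complete in the Sobolev scale. The Fourier restriction method covers $H^s$ for $s\ge-\frac12$ \cite{Bourgain,KPV,CKSTT}, and below this index the solution map is not uniformly continuous on bounded sets \cite{CCT}. Kappeler and Topalov \cite{KT} used integrability to prove global well-posedness for $s\ge-1$, and Killip and Vi\c san \cite{KV} gave another proof by commuting flows. The equation is ill-posed for $s<-1$ \cite{Molinet}.

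Numerical methods for rough data began with the low-regularity integrator of Hofmanov\'a and Schratz \cite{HS}. Convergence for every $s>0$ was obtained in \cite{RS,LW}. Cao, Li, Wu and Yao \cite{CLWY}, whose article is our starting point, went below $L^2$. For $-\frac12<s\le0$ they proved the error bound $CN^{-1/2-s}$ in $H^{-1/2}$, with $N$ modes and a step size slightly smaller than $N^{-2+2s}$. Their scheme needs at least $tN^{3-2s}$ operations to reach time $t$, and their constant $C$ grows exponentially with $t$.

Integrability suggests that large times should be much cheaper. For the Benjamin--Ono equation, Alama Bronsard, Chen and Dolbeault \cite{ACD} turned G\'erard's explicit formula into a scheme of cost $O(N^3)$, independent of $t$, with $L^2$ error $O((1+t)N^{1-s})$ for $s>1$. They point out that such a formula is not available for KdV. Bilman, Nabelek and Trogdon \cite{BNT} compute periodic KdV solutions at any time from a Riemann--Hilbert problem, and leave the error analysis open, including the error of approximating the data by finite-gap potentials. The fast nonlinear Fourier transforms of Wahls and Poor \cite{WP} address the direct spectral problem. We know of no earlier method for \eqref{eq:kdv} with a proved error bound and a cost that is sublinear in $t$.

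The contributions of this article are the following.
\begin{itemize}
\item \textit{Cost polylogarithmic in time.} For data with $N$ modes, the solution at time $t$ is computed to accuracy $\eps$ in $O(N\log^7(N(2+|t|)/\eps))$ operations, on numbers with polylogarithmically many digits (Theorem~\ref{thm:fast}). Up to logarithms, this is the cost of solving the linear Airy equation. There is no smallness assumption and no CFL condition.
\item \textit{A long-time error bound for all $s>-1$.} The error in $H^{-1}$ is $O(N^{-1-s}+|t|N^{-2-2s})$ (Theorem~\ref{thm:rough}). It stays of the order of the best approximation by $N$ modes until $|t|\sim N^{1+s}$. White noise and Dirac masses are included.
\item \textit{A matching lower bound.} Both terms are unavoidable (Theorem~\ref{thm:lower}). This determines the complexity of \eqref{eq:kdv} jointly in the accuracy and the final time, up to a logarithmic factor (Corollary~\ref{cor:complexity}).
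\end{itemize}

\noindent\textbf{Outline of the article.} Section~\ref{sec:main} contains the scheme and the results, and Section~\ref{sec:prelim} collects the spectral theory that we need. In Section~\ref{sec:actions} we evaluate the action variables in almost linear time. Theorems~\ref{thm:fast}, \ref{thm:rough} and \ref{thm:lower} are proved in Sections~\ref{sec:band}, \ref{sec:rough} and \ref{sec:lower}. The proofs of four lemmas are given in the appendices.

\section{Main results and methodology}\label{sec:main}

Let $H_0^s$ be the space of real periodic distributions with zero mean and finite norm $\|f\|_{s}^2=\sum_{k\ne0}|2\pi k|^{2s}|\hat f_k|^2$, and abbreviate $\|\cdot\|=\|\cdot\|_{-1}$. Let $\Pi_N$ be the projection onto the modes $|k|\le N$, and put $\Pi_{>N}=1-\Pi_N$ and $\PP_N=\Pi_NH_0^{-1}$. We write $S(t)$ for the flow of \eqref{eq:kdv} on $H_0^{-1}$. A nonzero mean is removed by a Galilean transformation, and the normalization of \cite{CLWY} is obtained by multiplying $u$ by $6$.

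\subsection{Numerical scheme and main results}

The input consists of $\phi\in\PP_N$, a time $t\in\R$, a tolerance $\eps\in(0,1]$ and an integer $\ell\ge2$. We set
\[
M=N\ell,\qquad \delta=\frac{\eps}{(2+|t|)M^4}.
\]
For $q\in\PP_M$, $\lambda\in\CC$ and $0\le j<M$, let the matrix $Y_j(\xi)$ solve
\begin{equation}\label{eq:cell}
\partial_\xi Y_j=\begin{pmatrix}0&1\\ M^{-2}\big(q(\frac{j+\xi}{M})-\lambda\big)&0\end{pmatrix}Y_j,\qquad Y_j(0)=\mathrm{Id},
\end{equation}
and let $\wt Y_j$ be the value at $\xi=1$ of its Taylor polynomial of degree $\ell$ at $\xi=0$. The discrete discriminant is $\wt\Delta(\lambda,q)=\operatorname{tr}(\wt Y_{M-1}\cdots\wt Y_0)$.

\smallskip
\textit{Step 1: discrete actions.} Scan the grid $\ell^{-1}\Z\cap[-\ell,\pi^2\ell^2]$ from the left, and let $\nu_1<\dots<\nu_\ell$ be the points where $\wt\Delta(\cdot,\phi)$ changes sign, zero being counted as positive. For $n>\ell$ put $\nu_n=\pi^2(n-\frac12)^2$. With
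\[
r_n=\tfrac12(\nu_{n+1}-\nu_n),\qquad \zeta_j=e^{2\pi ij/\ell},\qquad \lambda_{nj}=\nu_n+r_n(1+\zeta_j),
\]
define, for $1\le n\le M$, $q\in\PP_M$ and $\theta\in\R^M$,
\begin{equation}\label{eq:discrete}
\wt I_n(q)=\re\,\frac{2r_n^2}{\ell}\sum_{j=1}^{\ell}\zeta_j^2\bigg(\frac{\dot d_{nj}(q)^2}{4-d_{nj}(q)^2}\bigg)^{1/2},\qquad
\wt X_\theta(q)=\partial_x\nabla\sum_{n=1}^M\theta_n\wt I_n(q).
\end{equation}
Here $d_{nj}$ and $\dot d_{nj}$ are the values of $\wt\Delta$ and $\partial_\lambda\wt\Delta$ at $\lambda_{nj}$ as returned by the nonuniform FFT of Section~\ref{sec:actions}. The root is the principal one, and $\nabla$ is the $L^2$ gradient on $\PP_M$.

\textit{Step 2: frequencies.} Let $V=-\phi'''+6\phi\phi'$. Define $A:\R^M\to(\PP_M,\|\cdot\|)$ by $Ab=\wt X_b(\phi)$, and let $\Lambda=\operatorname{diag}(n^{-1}\wt I_n(\phi)+\delta^2)$. Starting from $b=0$, repeat $\ell^2$ times
\begin{equation}\label{eq:richardson}
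b\leftarrow b-\ell^{-1}\Lambda^{-1}\big((A^*A+\delta^2)b-A^*V\big),
\end{equation}
and call the result $\wt\omega$.

\textit{Step 3: reduction of the phases.} Choose $\theta_n\in[-4,4]$ with $\theta_n\equiv t\wt\omega_n\pmod{2\pi}$.

\textit{Step 4: time stepping.} Integrate $\dot v=\wt X_\theta(v)$, $v(0)=\phi$, over $[0,1]$ in $\ell$ steps of size $1/\ell$, as follows. Let $\tau_i=(1-\cos(\pi i/\ell))/(2\ell)$, $0\le i\le\ell$, and let $w_{ik}$ be the integral over $[0,\tau_i]$ of the $k$th Lagrange polynomial for these nodes. One step is the map $v\mapsto v_\ell^{(\ell)}$, where
\begin{equation}\label{eq:picard}
v_i^{(0)}=v,\qquad v_i^{(m+1)}=v+\sum_{k=0}^{\ell}w_{ik}\wt X_\theta\big(v_k^{(m)}\big),\qquad 0\le m<\ell.
\end{equation}
The output $U\in\PP_M$ is the result of the last step.

\smallskip
An \emph{operation} means reading one number, an arithmetic operation, a comparison, a rounding, or the evaluation of an elementary function.

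\begin{theorem}\label{thm:fast}
For every compact set $\K\subset H_0^{-1}$ there is a constant $C_0$ with the following property. Let $N\ge1$, $\phi\in\K\cap\PP_N$, $t\in\R$, $\eps\in(0,1]$ and
\begin{equation}\label{eq:ell}
\ell\ge C_0\log\big(N(2+|t|)/\eps\big).
\end{equation}
Then the scheme is well defined, it uses $O(N\ell^7)$ operations, and $\|S(t)\phi-U\|\le\eps$. This remains true in fixed-point arithmetic with $\ell^{O(1)}$ binary digits.
\end{theorem}

For rough data we use the Besov balls
\[
B_R^s=\big\{\phi\in H_0^{-1}:\ \|\Pi_{>n}\phi\|\le R(1+n)^{-1-s}\text{ for all integers }n\ge0\big\},\qquad s>-1.
\]
The set $B_R^s$ is convex, compact in $H_0^{-1}$ and invariant under $\Pi_N$. It contains the ball $\|\phi\|_s\le R$.

\begin{theorem}\label{thm:rough}
Let $s>-1$, $-1\le\gamma<s$ and $R>0$. There are constants $C_1=C_1(s,R)$ and $C=C(s,R,\gamma)$ such that the following holds for all $\phi\in B_R^s$, $N\ge1$ and $t\in\R$. Apply the scheme to $\Pi_N\phi$ with $\eps=N^{-1-s}$ and $\ell\ge C_1\log(N(2+|t|))$, and put $u_N(t)=\Pi_NU$. Then
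\begin{equation}\label{eq:rough}
\|S(t)\phi-u_N(t)\|_{\gamma}\le CN^{\gamma-s}\big(1+|t|N^{-1-s}\big).
\end{equation}
\end{theorem}

With $\gamma=-\frac12$ and $-\frac12<s\le0$, this is the accuracy of \cite{CLWY}, obtained for every $|t|\le N^{1+s}$ in $O(N\log^7(2N))$ operations.

A \emph{method with $N$ measurements} is any deterministic rule that evaluates at most $N$ real linear functionals of $\phi$ and then returns an element $\mathcal A(\phi)$ of $H_0^{-1}$. Each functional may be chosen in view of the earlier values, the rule may depend on $s$, $R$ and $t$, and there is no limit on the computation it performs.

\begin{theorem}\label{thm:lower}
Let $s>-1$ and $R>0$. There is $c>0$ such that, for all $N\ge1$ and $t\in\R$, every method with $N$ measurements satisfies
\[
\sup_{\|\phi\|_s\le R}\|S(t)\phi-\mathcal A(\phi)\|\ge c\big(N^{-1-s}+\min\{1,|t|N^{-2-2s}\}\big).
\]
\end{theorem}

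Solving the last two bounds for $N$ gives the complexity of the problem.

\begin{corollary}\label{cor:complexity}
Let $s>-1$, $R>0$, $t\in\R$ and $0<\eps<\eps_0(s,R)$. The least number of operations that suffices to compute $S(t)\phi$ from the Fourier coefficients of $\phi$, within $\eps$ in $H^{-1}$ and for all $\|\phi\|_s\le R$, lies between $c\,\mathcal N$ and $C\mathcal N\log^7\mathcal N$, where $c,C$ depend only on $s,R$ and
\[
\mathcal N=\eps^{-\frac1{1+s}}+(|t|/\eps)^{\frac1{2+2s}}.
\]
\end{corollary}

\begin{corollary}\label{cor:data}
Let $\phi\in H_0^{-1}$.
\begin{enumerate}
\item[(i)] Apply the scheme to $\Pi_N\phi$ with $\eps=1/N$ and $\ell=\lceil\log^2(N(2+|t|))\rceil$. Then $U\to S(t)\phi$ in $H^{-1}$ as $N\to\infty$, locally uniformly in $t$.
\item[(ii)] If $\phi$ is a finite signed measure, or almost any sample of white noise, then the error in \textup{(i)} is at most $C_\phi(N^{-1/2}+|t|N^{-1})$ for all large $N$ and all $t$.
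\item[(iii)] If $\phi$ is real analytic, then $S(t)\phi$ can be computed within $\eps$ in $H^{-1}$ in $C_\phi\log^8((2+|t|)/\eps)$ operations.
\end{enumerate}
\end{corollary}

\subsection{Sketch of the proof}

In Birkhoff coordinates, $S(t)$ rotates the $n$th coordinate by an angle $t\omega_n$ of size $|t|n^3$. A time-stepping method follows all these turns, although only their residues $\theta_n$ modulo $2\pi$ matter. The Hamiltonian flow of the action $I_n$ rotates the $n$th coordinate with unit speed. Hence $S(t)\phi$ is also the time-one map of the Hamiltonian $\sum\theta_nI_n$ applied to $\phi$. Since $\theta$ is bounded, this flow is an analytic ordinary differential equation in $H^{-1}$, with bounds independent of $N$ and $t$. The use of a commuting flow that is an ordinary differential equation in $H^{-1}$ comes from \cite{KV}. The flows there approximate $S(t)$, whereas ours is fitted to $\phi$ and $t$.

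We never compute the Birkhoff map or its inverse. The actions are contour integrals of the discriminant of Hill's operator \cite{FM}, so they can all be evaluated at once by fast multiplication of transfer matrices, as in \cite{WP}. Reverse differentiation \cite{BS} gives the vector field at the same cost. The frequencies are found by expanding the KdV vector field in the vector fields of the actions. This is well conditioned after a diagonal scaling, in exactly the norm that controls the error.

For rough data we must also estimate how truncation changes the frequencies. Their analyticity on $H^{-1}$ \cite{KT,KM} gives a change $O(nN^{-1-s})$ in $\omega_n$, which is not enough. We prove the bound $O(N^{-2-2s})$ for $n\le cN$. It follows from two facts: $\omega_n$ depends little on distant spectral gaps, and the low gaps depend little on high Fourier modes. The lower bound shows that a change of this size does occur, when two adjacent high modes act on the first mode. A related effect of high modes on low ones obstructs Galerkin approximation in \cite{CKSTT2}.

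\medskip
\noindent\textbf{Notations.} The letters $c,C$ and the symbols $\lesssim,\sim$ refer to positive constants that depend only on $\K$, or on $s,R,\gamma$ when $\K=B_R^s$. We put $a=1+s$. A quantity is \emph{negligible} if it is at most $Ce^{-c\ell}$. By \eqref{eq:ell} we have $M\le\delta^{-1}\le\ell^4e^{4\ell/C_0}$. Thus, if $C_0$ is large, a negligible quantity remains negligible after multiplication by a fixed power of $M$, $\delta^{-1}$ or $e^{\sqrt\ell}$, and it is smaller than $\delta^3$. We increase $C_0$ finitely many times in this way. In particular, $\ell$ is large.

\section{Birkhoff coordinates and preliminary results}\label{sec:prelim}

Let $q=w'$, where $w\in L^2(\T;\CC)$ has zero mean. Hill's equation $-y''+qy=\lambda y$ is understood as the system
\begin{equation}\label{eq:hill}
\begin{pmatrix}y\\ y'-wy\end{pmatrix}'=\begin{pmatrix}w&1\\-w^2-\lambda&-w\end{pmatrix}\begin{pmatrix}y\\ y'-wy\end{pmatrix}.
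\end{equation}
The trace $\Delta(\lambda,q)$ of its propagator over one period is entire in $(\lambda,q)$. We write $\dot\Delta=\partial_\lambda\Delta$.

The following facts hold for real $q\in H_0^{-1}$; see \cite{KMT} and \cite[Section 2]{KM}. The zeros of $\Delta^2-4$ are $\lambda_0^+<\lambda_1^-\le\lambda_1^+<\lambda_2^-\le\cdots$. The $n$th gap is $G_n=[\lambda_n^-,\lambda_n^+]$, and $(-1)^n\Delta\ge2$ on it. The $n$th band is $[\lambda_{n-1}^+,\lambda_n^-]$. The zeros of $\dot\Delta$ are simple, and consist of one point $\lambda_n^\bullet$ in each $G_n$. All these points depend continuously on $q$, and
\begin{equation}\label{eq:product}
\frac{\dot\Delta^2}{4-\Delta^2}=\frac1{4(\lambda-\lambda_0^+)}\prod_{n\ge1}\frac{(\lambda-\lambda_n^\bullet)^2}{(\lambda-\lambda_n^-)(\lambda-\lambda_n^+)}.
\end{equation}
For nonreal $\lambda$, the modulus of the argument of \eqref{eq:product} is at most the total angle that $G_0=(-\infty,\lambda_0^+]$ and the gaps subtend at $\lambda$. This angle is less than $\pi$. Hence \eqref{eq:product} does not take values in $(-\infty,0]$ outside $\bigcup_{n\ge0}G_n$.

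The principal square root of \eqref{eq:product} is the derivative of the quasimomentum $p$, which satisfies $2\cos p=\Delta$ and $p(\lambda\pm i0)=\pi n\pm i\arcosh(|\Delta|/2)$ on $G_n$. For smooth $q$, it maps the complement of $G_0$ and the nondegenerate gaps conformally onto the right half-plane with the nondegenerate slits
\[
\Sigma_n=\pi n+i[-h_n,h_n],\qquad \cosh h_n=\tfrac12|\Delta(\lambda_n^\bullet)|,\quad h_n\ge0,
\]
removed \cite{MO}. If $\Gamma_n$ encircles $G_n$ counterclockwise and no other gap, the $n$th action is
\begin{equation}\label{eq:action}
I_n=\frac1{\pi i}\oint_{\Gamma_n}\lambda\Big(\frac{\dot\Delta^2}{4-\Delta^2}\Big)^{1/2}\d\lambda=\frac i\pi\oint_{\Gamma_n}p\,\d\lambda=\frac2\pi\int_{G_n}\arcosh\frac{|\Delta|}2\,\d\lambda.
\end{equation}

Let $\mathfrak h$ be the space of sequences $(z_n)_{n\ne0}$ with $z_{-n}=\bar z_n$ and $\|z\|^2=\sum|2\pi n|^{-1}|z_n|^2<\infty$. The projections $\Pi_N$ act on it in the obvious way. A real sequence $(\theta_n)_{n\ge1}$ acts by multiplication, with $\theta_{-n}=-\theta_n$, and finite sequences are extended by zero.

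\begin{theorem}[Birkhoff coordinates \cite{KP,KMT,KT,KM}]\label{thm:birkhoff}
There is a real analytic diffeomorphism $\Phi:H_0^{-1}\to\mathfrak h$, $q\mapsto(z_n(q))$, with the following properties.
\begin{enumerate}
\item[(i)] $\Phi(0)=0$, $\d\Phi(0)q=(|2\pi n|^{-1/2}\hat q_n)$, and $|z_n|^2=I_n$. The discriminant depends only on the actions. Potentials with finitely many nonzero actions are smooth, and $\sum_{n\ge1}4\pi nI_n=\|q\|_0^2$ on $H_0^0$.
\item[(ii)] $\d\Phi$ maps the vector field $\partial_x\nabla\sum\theta_nI_n$ to $i\theta z$, for finitely supported $\theta$. Moreover, $z_n(q(\cdot+y))=e^{2\pi iny}z_n(q)$.
\item[(iii)] $\Phi(S(t)q)=e^{it\omega(q)}\Phi(q)$, where $\omega=(\omega_n)_{n\ge1}$ depends only on the actions. The map $q\mapsto((\omega_n-(2\pi n)^3)/n)_{n\ge1}$ is real analytic from $H_0^{-1}$ to the bounded sequences, and $\omega_1=(2\pi)^3-6I_1+O(\|q\|^4)$ near $q=0$.
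\end{enumerate}
\end{theorem}

For $z=\Phi(q)$ we write
\[
\mathcal R_\theta q=\Phi^{-1}(e^{i\theta}z),\qquad X_\theta(q)=\d\Phi^{-1}(z)[i\theta z],\qquad \mathcal T(q)=\{\mathcal R_\theta q:\theta\text{ real}\}.
\]
Given a compact set $\K$, let $\K^*$ consist of all $q$ for which there is $\phi\in\K$ with $|z_n(q)|\le|z_n(\phi)|$ for every $n$. This set is compact and invariant under all $\mathcal R_\theta$. By compactness, $\Phi$ and $\Phi^{-1}$ extend holomorphically to complex neighborhoods of fixed radius of $\K^*$ and $\Phi(\K^*)$, where they and their differentials are bounded and Lipschitz. Hence the fields $X_\theta$ with $|\theta|_\infty\le4$ are uniformly bounded and Lipschitz near $\K^*$, and
\begin{equation}\label{eq:riesz}
\|X_\theta(q)\|^2\sim\sum_{n\ge1}n^{-1}I_n(q)\theta_n^2\qquad(q\in\K^*)
\end{equation}
whenever the sum is finite. The next three lemmas are proved in Appendix~\ref{app:A}.

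\begin{lemma}[Decay of the tails]\label{lem:tails}
\textup{(i)} If $\phi\in\K\cap\PP_N$, $q\in\mathcal T(\phi)$ and $|\theta|_\infty\le4$, then
\[
\|\Pi_{>n}\Phi(q)\|+\|\Pi_{>n}X_\theta(q)\|\lesssim e^{-cn/N}.
\]
\textup{(ii)} If $\K=B_R^s$ and $q\in\K^*$, then $\|\Pi_{>n}\Phi(q)\|+\|\Pi_{>n}q\|\lesssim n^{-a}$.
\end{lemma}

\begin{lemma}[Bounds for Hill's equation]\label{lem:hill}
\textup{(i)} Let $\lambda=k^2$. The propagator of the vector $(y,(y'-wy)/\max\{1,|k|\})$ over any interval of length at most one is $O(e^{|\im k|})$, uniformly for complex $q$ with $\|q\|$ bounded.

\textup{(ii)} Uniformly on $\K^*$, we have $\Delta(k^2,q)-2\cos k\to0$ as $\re k\to\infty$ in any horizontal strip, and $(\lambda_n^\pm)^{1/2}-\pi n\to0$.

\textup{(iii)} On $\K^*$ we have $h_n^2\lesssim I_n/n$.
\end{lemma}

Let $J_n(q)$ be the interval in the $n$th band on which $|\Delta|\le1$. It is the same for all points of $\mathcal T(q)$.

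\begin{lemma}[Uniform contours]\label{lem:contours}
There is $\eta\in(0,1)$ with the following property. Let $q_0\in\K^*$, $n\ge1$, $\nu\in J_n(q_0)$, $\nu'\in J_{n+1}(q_0)$, $r=\frac12(\nu'-\nu)$ and $\lambda(\zeta)=\nu+r(1+\zeta)$. Then $r\sim n$, and $\lambda(\zeta)=k^2$ with $|k-\pi n|\lesssim1$ for $|\zeta|\le2$. If $q$ is complex, $\|q-q_0\|\le\eta$ and $\big||\zeta|-1\big|\le\eta$, then $D(\zeta)=\Delta(\lambda(\zeta),q)$ satisfies
\begin{equation}\label{eq:contours}
|D|+|D'|\le C,\qquad |4-D^2|\ge c,\qquad \operatorname{dist}\Big(\frac{D'^2}{4-D^2},(-\infty,0]\Big)\ge c.
\end{equation}
\end{lemma}

We take $\eta$ so small that the bounds on $X_\theta$ hold within distance $\eta$ of $\K^*$.

\section{Fast evaluation of the actions}\label{sec:actions}

In this section and the next, the assumptions of Theorem~\ref{thm:fast} are in force.

\begin{lemma}\label{lem:disc}
Let $q$ lie in the complexification of $\PP_M$, within distance $1$ of $\K^*$. Let $\lambda=k^2$ with $|k|\le9M$ and $|\im k|\le\sqrt\ell$. Then $\wt\Delta-\Delta$ and its $\lambda$-derivative are negligible. All products $\wt Y_j\wt Y_{j-1}\cdots\wt Y_i$ and their $\lambda$-derivatives are $O(Me^{\sqrt\ell})$.
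\end{lemma}

\begin{proof}
We work in the larger region $|k|\le9M+1$, $|\im k|\le\sqrt\ell+1$. The statements on derivatives then follow from Cauchy's estimate on unit discs in $\lambda$.

For complex $|\xi|\le2$ we have $|q(\frac{j+\xi}M)|\lesssim\sum|\hat q_n|\lesssim M^{3/2}$. So the coefficients of \eqref{eq:cell} are bounded on this disc, and $|\wt Y_j-Y_j(1)|\lesssim2^{-\ell}$. A product of consecutive matrices $Y_j(1)$ is a propagator for $(y,y'/M)$. By Lemma~\ref{lem:hill}(i) and $\|w\|_{L^\infty}\lesssim M^{1/2}$, its norm is at most $B=CMe^{\sqrt\ell}$. Expand a product of consecutive $\wt Y_j$ in the errors $\wt Y_j-Y_j(1)$. It differs from the exact product by at most $B\big((1+CB2^{-\ell})^M-1\big)$, which is negligible.
\end{proof}

\begin{lemma}\label{lem:nu}
Step 1 finds exactly $\ell$ sign changes, and $\nu_n\in J_n(\phi)$ for all $n$. This remains true if the values of $\wt\Delta$ are perturbed by negligible amounts.
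\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hill}(ii), $\nu_n\in J_n$ for $n>\ell$, and the scanned interval contains $J_1,\dots,J_\ell$ and misses all other $J_n$. Outside these intervals $|\Delta|>1$, so the computed sign is correct. Lemma~\ref{lem:contours} at $\zeta=-1$ gives $|\dot\Delta|\sim1/n$ on $J_n$. For $n\le\ell$, the values of $\Delta$ at consecutive grid points of $J_n$ therefore differ by at least $c\ell^{-2}$ and at most $C\ell^{-1}$. By Lemma~\ref{lem:disc}, the computed values are strictly monotone along these points, and they run from almost $\pm1$ to almost $\mp1$.
\end{proof}

We now specify the numbers $d_{nj}$ and $\dot d_{nj}$, using the product tree of \cite{WP} and the Taylor-series form of the nonuniform FFT \cite{AD}. Under the substitution
\[
\lambda=k^2,\qquad k=8M\sin(\vartheta/2),
\]
the entries of $\wt Y_j$ become trigonometric polynomials in $\vartheta$ of degree at most $\ell$. Thus $\wt\Delta$ and $\partial_\lambda\wt\Delta$ become trigonometric polynomials $F$ and $\dot F$ of degree at most $M\ell$. By Lemma~\ref{lem:contours}, $|\lambda_{nj}|^{1/2}\le4M$, and $\vartheta_{nj}=2\arcsin(\lambda_{nj}^{1/2}/(8M))$ satisfies $|\im\vartheta_{nj}|\lesssim1/M$. Take the Taylor polynomials of degree $\ell$ of $F$ and $\dot F$ at a point of $\frac{2\pi}{M\ell}\Z$ nearest to $\vartheta_{nj}$. We define $d_{nj}$ and $\dot d_{nj}$ as their values at $\vartheta_{nj}$. They are polynomials in $q$.

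By Lemma~\ref{lem:disc}, $F$ and $\dot F$ are $O(Me^{\sqrt\ell})$ on the strip $|\im\vartheta|\le\sqrt\ell/(8M)$. The distance from $\vartheta_{nj}$ to the expansion point is $O(1/M)$, so the Taylor remainders are $O(Me^{\sqrt\ell}2^{-\ell})$. Hence, for $q$ as in that lemma,
\begin{equation}\label{eq:nodes}
d_{nj}(q)-\Delta(\lambda_{nj},q)\quad\text{and}\quad\dot d_{nj}(q)-\dot\Delta(\lambda_{nj},q)\quad\text{are negligible.}
\end{equation}

\begin{lemma}\label{lem:field}
Let $q\in\PP_M$ be within distance $\eta/2$ of $\mathcal T(\phi)$. For $n\le M$ and $\theta\in\R^M$,
\[
|\wt I_n(q)-I_n(q)|\lesssim e^{-c\ell},\qquad\|\wt X_\theta(q)-\Pi_MX_\theta(q)\|\lesssim e^{-c\ell}|\theta|_\infty .
\]
Each of $(\wt I_n(q))_{n\le M}$, $\wt X_\theta(q)$ and $A^*v$, for $v\in\PP_M$, can be computed in $O(M\ell^3)$ operations.
\end{lemma}

\begin{proof}
Choose $q_0\in\mathcal T(\phi)$ with $\|q-q_0\|\le\eta/2$, and apply Lemma~\ref{lem:contours} with $\nu=\nu_n$ and $\nu'=\nu_{n+1}$. By \eqref{eq:contours} and continuity, these two points stay inside their bands for all real potentials in the $\eta$-ball about $q_0$. Since $\oint\d p=0$, formula \eqref{eq:action} becomes
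\[
I_n=\frac{r_n}{\pi}\int_0^{2\pi}\zeta^2\Big(\frac{D'(\zeta)^2}{4-D(\zeta)^2}\Big)^{1/2}\d\varphi,\qquad\zeta=e^{i\varphi}.
\]
The right side is holomorphic on the complex $\eta$-ball. Its integrand is bounded and holomorphic on a fixed annulus, so the trapezoidal rule with $\ell$ nodes has a negligible error. By \eqref{eq:contours} and \eqref{eq:nodes}, replacing $D$ and $D'$ at the nodes by $d_{nj}$ and $r_n\dot d_{nj}$ preserves holomorphy and adds a negligible error. The result is the sum in \eqref{eq:discrete}, before its real part is taken. This sum thus differs from $I_n$ by a negligible holomorphic function on the complex $\eta/2$-ball about $q$ in $\PP_M$. Cauchy's estimate bounds the gradient of the difference in $H^1$. Both estimates follow on summing over $n$.

We turn to the cost, and note that $\log(M\ell)=O(\ell)$. The Taylor coefficients of $q$ at all points $j/M$ require $\ell$ FFTs of length $M$. The power series recursion for \eqref{eq:cell} gives the coefficients in $\vartheta$ of one pair $(\wt Y_j,\partial_\lambda\wt Y_j)$ in $O(\ell^3)$ operations. Multiplying these pairs along a binary tree, by FFT and the product rule, costs $O(M\ell\log^2(M\ell))$. The Taylor coefficients of $F$ and $\dot F$ on the grid require $2\ell+2$ FFTs of length $M\ell$, and each of the $M\ell$ nodes then costs $O(\ell)$. The total is $O(M\ell^3)$.

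As a function of $q$, this computation is a fixed sequence of arithmetic operations and square roots. Applying the chain rule backwards along it gives the gradient of $\sum\theta_n\wt I_n$ at a constant multiple of the cost \cite{BS,GW}. Applying the chain rule forwards gives the derivative of $(\wt I_n)_n$ in one direction, again at a constant multiple of the cost. It remains to note that $(A^*v)_n=\d\wt I_n(\phi)[\partial_x^{-1}v]$.
\end{proof}

\section{Error estimate for band-limited data}\label{sec:band}

\subsection{The frequencies}

\begin{lemma}\label{lem:freq}
The phases of Step 3 satisfy $\|\mathcal R_\theta\phi-S(t)\phi\|\le\eps/4$.
\end{lemma}

\begin{proof}
Let $|\cdot|$ be the Euclidean norm on $\R^M$. By Lemmas~\ref{lem:field} and \ref{lem:tails}(i),
\begin{equation}\label{eq:A}
\|Ab-X_b(\phi)\|\le\delta^3|b|,\qquad|\wt I_n(\phi)-I_n(\phi)|\le\delta^3.
\end{equation}
Together with \eqref{eq:riesz}, this gives
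\[
\|Ab\|^2+\delta^2|b|^2\sim\sum_{n\le M}(n^{-1}I_n+\delta^2)b_n^2\sim b\cdot\Lambda b.
\]
So $\Lambda^{-1}(A^*A+\delta^2)$, which is self-adjoint for the inner product defined by $\Lambda$, has its spectrum in $[c,C]$. In the corresponding norm, \eqref{eq:richardson} is a contraction with factor $1-c/\ell$. Its fixed point $b^*$ minimizes $\|V-Ab\|^2+\delta^2|b|^2$.

Differentiating Theorem~\ref{thm:birkhoff}(iii) at $t=0$ gives $V=X_\omega(\phi)$, where $|\omega_n|\lesssim n^3$. Let $\omega'=(\omega_n)_{n\le M}$, so that $|\omega'|\lesssim M^{7/2}$. The sum $\sum_{n>M}n^5I_n$ is negligible by Lemma~\ref{lem:tails}(i). Hence $\|V-A\omega'\|\le\delta$, by \eqref{eq:riesz} and \eqref{eq:A}. Comparing $b^*$ with $\omega'$, we find
\[
\|V-Ab^*\|+\delta|b^*|\lesssim\delta M^{7/2}.
\]
After $\ell^2$ iterations, $|\wt\omega-b^*|\lesssim\delta^{-1}e^{-c\ell}|b^*|$ is negligible. Using \eqref{eq:riesz} and \eqref{eq:A} once more, we obtain
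\[
\sum_{n\le M}n^{-1}I_n(\wt\omega_n-\omega_n)^2\lesssim\delta^2M^7.
\]
Since $e^{i\theta_n}=e^{it\wt\omega_n}$ for $n\le M$, and $\Phi^{-1}$ is Lipschitz on $\Phi(\K^*)$,
\[
\|\mathcal R_\theta\phi-S(t)\phi\|\lesssim|t|\delta M^{7/2}+\|\Pi_{>M}\Phi(\phi)\|\lesssim\eps M^{-1/2}.
\]
As $M\ge\ell$ is large, the lemma follows.
\end{proof}

\subsection{The reduced flow}

\begin{lemma}\label{lem:ode}
In Step 4, all arguments of $\wt X_\theta$ lie within distance $\eta/2$ of $\mathcal T(\phi)$, and $\|U-\mathcal R_\theta\phi\|$ is negligible.
\end{lemma}

\begin{proof}
The curve $q(\sigma)=\mathcal R_{\sigma\theta}\phi$ solves $\dot q=X_\theta(q)$. Since $|\theta|_\infty\le4$, it is bounded and holomorphic, with values in $H^{-1}$, on a fixed strip $|\im\sigma|\le c$. The Lebesgue constant of the Chebyshev nodes $\tau_i$ is $O(\log\ell)$. Therefore $\sum_k|w_{ik}|\lesssim\ell^{-1}\log\ell$, and comparison with a Taylor polynomial shows that $\dot q$ is interpolated on each step with a negligible error. If $v\in\PP_M$ and $\|v-q(\sigma)\|\le\eta/2$, then Lemmas~\ref{lem:field} and \ref{lem:tails}(i) give
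\[
\|\wt X_\theta(v)-\dot q(\sigma)\|\lesssim\|v-q(\sigma)\|+e^{-c\ell}.
\]
Let $e_j$ be the error after $j$ steps, and let $E_m=\max_i\|v_i^{(m)}-q(j/\ell+\tau_i)\|$ in the next step. As long as these errors are at most $\eta/2$, we have
\[
E_0\le e_j+C\ell^{-1},\qquad E_{m+1}\le e_j+\mu E_m+Ce^{-c\ell},\qquad\mu=C\ell^{-1}\log\ell\le\tfrac12.
\]
It follows that $E_m\le(1+2\mu)e_j+Ce^{-c\ell}+C\ell^{-1}2^{-m}$, and so $e_{j+1}\le(1+2\mu)e_j+Ce^{-c\ell}$. Since $e_0=0$, we get $e_j\le\ell^{C}e^{-c\ell}$ for $j\le\ell$. In particular $E_m\lesssim\ell^{-1}$, which closes the induction.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:fast}}

By Lemmas~\ref{lem:freq} and \ref{lem:ode}, the error in exact arithmetic is at most $\eps/2$. Step 1 evaluates $F$ at $O(\ell^3)$ points, which costs $O(M\ell^4)$ by direct summation. Steps 2 and 4 make $O(\ell^2)$ and $O(\ell^3)$ calls to the procedures of Lemma~\ref{lem:field}, and these calls dominate their cost. The total is $O(M\ell^6)=O(N\ell^7)$.

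It remains to consider rounding. Fix the discrete choices made by the rounded computation: the points $\nu_n$, the branches of $\lambda_{nj}^{1/2}$, the expansion points, and the multiples of $2\pi$ subtracted in Step 3. We compare it with the exact computation that uses the same choices. The proofs above apply to the latter, because they need only $\nu_n\in J_n$, a distance $O(1/M)$ to the expansion points, and $|\theta_n|\le4$. Subtracting the multiple of $2\pi$ nearest to the rounded value of $t\wt\omega_n$ leaves a margin for the last condition. Constants such as $\vartheta_{nj}$ and $w_{ik}$ are computed to the working precision.

If all sums are arranged as binary trees, the scheme has $\ell^{O(1)}$ layers of sums, products, reciprocals and square roots. Every exact intermediate value is at most $2^{\ell^{O(1)}}$. For the evaluation of $\wt\Delta$ and $\wt I_n$ this follows from Lemma~\ref{lem:disc} and \eqref{eq:contours}, and for the iterates it follows from the proofs of Lemmas~\ref{lem:freq} and \ref{lem:ode}. In the two chain rule sweeps, each value is a sum of $2^{\ell^{O(1)}}$ products of $\ell^{O(1)}$ factors of this size. By \eqref{eq:contours} and $\Lambda\ge\delta^2/2$, the arguments of all reciprocals and square roots stay at distance at least $2^{-\ell^{O(1)}}$ from their singular sets. Each layer therefore magnifies small absolute errors by at most $2^{\ell^{O(1)}}$, and so does the whole scheme. Hence $\ell^{O(1)}$ digits keep the effect of rounding below $\eps/2$. \qed

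\section{Error estimate for rough data}\label{sec:rough}

In this section $\K=B_R^s$, except in the proof of Corollary~\ref{cor:data}.

\subsection{Effect of the truncation on the frequencies}

The first lemma says that $\omega_n$ depends mainly on the gaps with index near $n$. It is proved in Appendix~\ref{app:B}.

\begin{lemma}[Locality of the frequencies]\label{lem:local}
For all $q,\tilde q\in\K^*$ and $n\ge1$,
\[
|\omega_n(q)-\omega_n(\tilde q)|\lesssim\sum_{m\ge1}\frac{m\,|h_m(q)^2-h_m(\tilde q)^2|}{(1+|n-m|)^2}.
\]
\end{lemma}

The second says that the high modes change the low gaps only by the square of their $H^{-1}$ bound.

\begin{lemma}\label{lem:heights}
There is $c_1>0$ such that, for every smooth $\phi\in B_R^s$ and $1\le m\le c_1N$,
\[
m\,|h_m(\phi)^2-h_m(\Pi_N\phi)^2|\lesssim N^{-2a}.
\]
\end{lemma}

\begin{proof}
Since $\lambda_m^\bullet$ is a simple zero of $\dot\Delta$, the function $\cosh h_m$ is smooth in $q$, with gradient $\pm\frac12\nabla\Delta(\lambda_m^\bullet)$. Moreover, $|h^2-\tilde h^2|\le2|\cosh h-\cosh\tilde h|$. We integrate the gradient along the segment from $\Pi_N\phi$ to $\phi$. As $\|\Pi_{>N}\phi\|\lesssim N^{-a}$, it suffices to prove that every smooth $q\in B_R^s$ satisfies
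\begin{equation}\label{eq:gradient}
\|\Pi_{>N}\partial_x\nabla\Delta(\lambda_m^\bullet,q)\|_{L^2}\lesssim m^{-1}N^{-a}.
\end{equation}

We use the Miura representation. Let $\varrho$ be the logarithmic derivative of the positive periodic ground state. Then $q-\lambda_0^+=\varrho'+\varrho^2$ and $\|\varrho\|_{L^2}^2=-\lambda_0^+\lesssim1$. Put $\alpha(n)=\|\Pi_{>n}\varrho\|_{L^2}$. The Fourier coefficients of $\varrho^2$ with index above $n$ are $O(\alpha(n/2))$, so
\begin{equation}\label{eq:recursion}
\alpha(n)\lesssim n^{-a}+n^{-1/2}\alpha(n/2),\qquad\alpha(n)\lesssim1.
\end{equation}
Iterating $\lceil2a\rceil$ times gives $\alpha(n)\lesssim n^{-a}$.

Let $k=(\lambda_m^\bullet-\lambda_0^+)^{1/2}$. By compactness and Lemma~\ref{lem:hill}(ii), $k\sim m$. In the variables $(y,(y'-\varrho y)/k)$, Hill's equation at $\lambda_m^\bullet$ has the coefficient matrix
\[
L=\begin{pmatrix}\varrho&k\\-k&-\varrho\end{pmatrix}.
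\]
Let $Z(x)$ be its propagator from $x$ to $x+1$. Then $Z$ is periodic, $|Z|\le e^{\|\varrho\|_{L^1}}\lesssim1$ and $Z'=LZ-ZL$. By variation of constants, $\nabla\Delta(x)$ is the value at $x+1$ of the solution with $y(x)=0$ and $y'(x)=1$. That is, $\nabla\Delta=Z_{12}/k$.

Put $\beta(n)=\|\Pi_{>n}Z'\|_{L^2}$, and let $n\ge k$. The terms of $LZ-ZL$ that contain $k$ contribute at most $2k\|\Pi_{>n}Z\|_{L^2}\le\beta(n)/\pi$. Hence $\beta(n)\lesssim\|\Pi_{>n}(\varrho Z)\|_{L^2}\lesssim1$. Splitting $\varrho$ at the frequency $n/2$, we also obtain
\[
\beta(n)\lesssim\alpha(n/2)\|Z\|_{L^\infty}+\|\varrho\|_{L^2}\|\Pi_{>n/2}Z\|_{L^\infty}\lesssim n^{-a}+n^{-1/2}\beta(n/2).
\]
Thus $\beta$ satisfies \eqref{eq:recursion} for $n\ge k$. It follows that $\beta(N)\lesssim N^{-a}$ if $N\ge2^{\lceil2a\rceil}k$, which proves \eqref{eq:gradient}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:rough}}

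We first show that
\begin{equation}\label{eq:truncation}
\|S(t)\phi-S(t)\Pi_N\phi\|\lesssim N^{-a}+|t|N^{-2a}.
\end{equation}
By the continuity of $S(t)$, we may assume that $\phi$ is a trigonometric polynomial. A tilde marks the quantities that belong to $\Pi_N\phi$. By Lemmas~\ref{lem:hill}(iii) and \ref{lem:tails}(ii), $\sum_{m>c_1N}(h_m^2+\tilde h_m^2)\lesssim N^{-2a}$. For $n\le c_1N/2$, Lemmas~\ref{lem:local} and \ref{lem:heights} therefore give
\[
|\omega_n-\tilde\omega_n|\lesssim\sum_{m\le c_1N}\frac{N^{-2a}}{(1+|n-m|)^2}+\sum_{m>c_1N}\frac{h_m^2+\tilde h_m^2}{m}\lesssim N^{-2a}.
\]
For every $n$ we have
\begin{equation}\label{eq:phase}
|e^{it\omega_n}z_n-e^{it\tilde\omega_n}\tilde z_n|\le|z_n-\tilde z_n|+|z_n|\min\{2,|t||\omega_n-\tilde\omega_n|\}.
\end{equation}
The left side of \eqref{eq:truncation} is thus bounded by a constant times
\[
\|\Pi_{>N}\phi\|+\|\Pi_{>c_1N/2}z\|+|t|N^{-2a}\|z\|,
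\]
and \eqref{eq:truncation} follows from Lemma~\ref{lem:tails}(ii).

Choose $C_1=(1+a)C_0$. By Theorem~\ref{thm:fast}, $\|S(t)\Pi_N\phi-U\|\le N^{-a}$. A dyadic summation of Lemma~\ref{lem:tails}(ii) gives $\|\Pi_{>N}S(t)\phi\|_\gamma\lesssim N^{\gamma-s}$. Hence
\[
\|S(t)\phi-\Pi_NU\|_\gamma\lesssim N^{1+\gamma}\|S(t)\phi-U\|+N^{\gamma-s}\lesssim N^{\gamma-s}(1+|t|N^{-a}),
\]
which is \eqref{eq:rough}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:data}]
For (i), apply Theorem~\ref{thm:fast} to the compact set $\{\phi\}\cup\{\Pi_N\phi:N\ge1\}$, and use the joint continuity of the flow. In (ii) we have $\sum_{|k|\le n}|\hat\phi_k|^2=O(n)$, which for white noise is the law of large numbers. So $\phi\in B_R^{-1/2}$ for some $R$, and \eqref{eq:truncation} applies. In (iii), Theorem~\ref{thm:birkhoff} gives $|\omega_n-\tilde\omega_n|\lesssim n\|\Pi_{>N}\phi\|$ and $\sum nI_n<\infty$. By \eqref{eq:phase}, the truncation error is $O((1+|t|)e^{-cN})$. We then take $N$ and $\ell$ to be multiples of $\log((2+|t|)/\eps)$.
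\end{proof}

\section{The lower bound}\label{sec:lower}

\begin{lemma}\label{lem:cubic}
Near $q=0$ we have $2\pi I_1(q)=|\hat v_1|^2+O(\|q\|^4)$, where $v=q-(\partial_x^{-1}q)^2$.
\end{lemma}

\begin{proof}
This is the usual first normal form step. For a smooth solution $q=w'$ of \eqref{eq:kdv},
\[
(\partial_t+\partial_x^3)(q-w^2)=-6w\Big(q^2-\int_\T q^2\,\d x\Big).
\]
So the time derivative of $|\hat v_1|^2$ has no terms of degree below four. The analytic function $2\pi I_1-|\hat v_1|^2$ is translation invariant, and it vanishes to third order by Theorem~\ref{thm:birkhoff}(i). As $I_1$ is conserved, its cubic term is invariant under the Airy flow. But a monomial $\hat q_j\hat q_k\hat q_l$ with $j+k+l=0$ rotates under that flow with the frequency $24\pi^3jkl\ne0$. The cubic term therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
As is standard in information-based complexity \cite{TWW}, we construct data that the method cannot distinguish. We may assume that $N$ is larger than a constant, since a method with $N$ measurements is also one with more measurements.

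Let $\phi_0=\beta\cos2\pi x$, where $\beta>0$ is small and depends only on $s$ and $R$. Run the method on $\phi_0$. The functions
\[
w=\sum_{j=N}^{2N}b_j\big(\sin(6\pi jx)+\sin(2\pi(3j+1)x)\big)
\]
form a space of dimension $N+1$. So there is such a $w$, with $\sum b_j^2=1$, for which all the functionals used vanish on $w'$. It satisfies
\[
\|w'\|=1,\qquad\|w'\|_s\lesssim N^a,\qquad\int_\T w^2e^{-2\pi ix}\,\d x=\tfrac12.
\]
Put $\phi_\alpha=\phi_0+\alpha w'$ for $|\alpha|\le\alpha_0=\beta N^{-a}$. If $\beta$ is small, then $\|\phi_\alpha\|_s\le R$. The method returns the same answer for all $\alpha$. Its worst error is therefore at least $d/2$, where $d$ is the diameter of $\{S(t)\phi_\alpha:|\alpha|\le\alpha_0\}$ in $H^{-1}$.

By Theorem~\ref{thm:birkhoff}(i), $\Phi(\phi_{\alpha_0})-\Phi(\phi_0)=\alpha_0\,\d\Phi(0)w'+O(\beta\alpha_0)$, and $\d\Phi(0)w'$ is a unit vector supported on $|n|>N$. Lemma~\ref{lem:tails}(i) gives $\|\Pi_{>N}\Phi(\phi_0)\|\lesssim e^{-cN}$. Hence the conserved quantity $\|\Pi_{>N}\Phi(\cdot)\|$ differs by at least $\alpha_0/2$ between $\phi_{\alpha_0}$ and $\phi_0$, and
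\begin{equation}\label{eq:first}
d\gtrsim\alpha_0.
\end{equation}

Next, $\omega_1(\beta\cos2\pi x+\alpha w')$ is a bounded holomorphic function of $(\alpha,\beta)$ on a bidisc, with radius and bound independent of $w$. In Lemma~\ref{lem:cubic} we have $\hat v_1=\frac12(\beta-\alpha^2)$. By Theorem~\ref{thm:birkhoff}(iii),
\[
\omega_1(\phi_\alpha)=8\pi^3-\frac{3}{4\pi}\beta^2+\frac3{2\pi}\beta\alpha^2+O(\alpha^4+\beta^4).
\]
By Cauchy's estimate, $\partial_\alpha^2\omega_1(\phi_\alpha)=3\beta/\pi+O(\beta^2)\ge\beta/2$ for $|\alpha|\le\beta$. So $\omega_1(\phi_\alpha)$ covers an interval of length $\beta\alpha_0^2/4$ as $\alpha$ ranges over $[-\alpha_0,\alpha_0]$. Choose $\alpha,\alpha'$ in this range with
\[
|t|\,|\omega_1(\phi_\alpha)-\omega_1(\phi_{\alpha'})|=\min\{1,|t|\beta\alpha_0^2/4\}.
\]
We have $|z_1(\phi_\alpha)|\gtrsim\beta$ and $|z_1(\phi_\alpha)-z_1(\phi_{\alpha'})|\lesssim\alpha_0$. Comparing the first Birkhoff coordinates of the two solutions at time $t$, we obtain $\min\{1,|t|\alpha_0^2\}\lesssim d+\alpha_0$. Together with \eqref{eq:first}, this proves the theorem.
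\end{proof}

\section{Conclusion}

For data with $N$ modes, the periodic KdV equation can be solved at any time at the cost of a polylogarithmic number of FFTs of length $N$. For rough data, what limits the computation at large times is the information contained in the unresolved modes. They shift the low frequencies by $O(N^{-2-2s})$, and this shift determines the complexity for every $s>-1$.

The results are asymptotic. We have not implemented the scheme or tried to lower the exponent $7$, and the constants obtained by compactness are not explicit. The method relies on integrability, and it does not apply as it stands to perturbations of \eqref{eq:kdv}.

\appendix

\section{Proofs of the lemmas in Section~\ref{sec:prelim}}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
Let $E_y$ multiply the $n$th coefficient of a function or a sequence by $e^{2\pi iny}$. For real $y$ we have $\Phi E_y=E_y\Phi$.

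(i) If $y$ is complex and $|y|\le c_2/N$, then $\|E_y\phi-\phi\|\lesssim c_2$. For small $c_2$, the identity $\Phi(E_y\phi)=E_y\Phi(\phi)$ extends to these $y$, by analytic continuation in each coordinate. Hence $\|E_yz-z\|\lesssim c_2$ for $z=\Phi(\phi)$. The same holds for $z=\Phi(q)$, because rotations are isometries that commute with $E_y$. The identity $E_yX_\theta(q)=\d\Phi^{-1}(E_yz)[i\theta E_yz]$ then extends in the same way. So $E_yz$ and $E_yX_\theta(q)$ are bounded, and we take $y=\pm ic_2/N$.

(ii) For $\phi\in\K$ let $\phi_j=\Pi_{2^j}\phi\in\K$ for $j\ge0$, and let $\phi_{-1}=0$. With $y=\pm ic_22^{-j}$,
\[
\|E_y(\Phi(\phi_j)-\Phi(\phi_{j-1}))\|=\|\Phi(E_y\phi_j)-\Phi(E_y\phi_{j-1})\|\lesssim\|\phi_j-\phi_{j-1}\|\lesssim2^{-aj}.
\]
Therefore $\|\Pi_{>n}\Phi(\phi)\|\lesssim\sum_{j\ge0}2^{-aj}e^{-cn/2^j}\lesssim n^{-a}$. This bound passes to $\K^*$ by its definition. For $q\in\K^*$, the truncations of $\Phi(q)$ lie in $\Phi(\K^*)$, and the same argument with $\Phi^{-1}$ bounds $\Pi_{>n}q$.
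\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hill}]
(i) For $|k|\le1$, apply Gronwall's inequality to \eqref{eq:hill}. For $|k|>1$, the coefficient matrix for $(y,(y'-wy)/k)$ is $k\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)$ plus a matrix that is bounded in $L^1$. The Hermitian part of the first term has norm $|\im k|$, and Gronwall's inequality applies again.

(ii) By (i) and Cauchy's estimate, $\Delta(k^2,q)$ is Lipschitz in $q$ on bounded sets, uniformly in a horizontal strip. The asymptotic formula is classical for smooth $q$, so it holds uniformly on compact sets. Apply it to $\{\sigma q:0\le\sigma\le1,\ q\in\K^*\}$. For a small $\epsilon>0$ and large $n$, we get $|\Delta|<2$ at $k=\pi n\pm\epsilon$ on this set. So $\lambda_n^\pm(\sigma q)^{1/2}$, which equals $\pi n$ at $\sigma=0$, stays within $\epsilon$ of $\pi n$.

(iii) By (i) and (ii), $\Delta$ is uniformly bounded on the discs $|\lambda-\lambda_n^\bullet|\le2n$. Thus $h_n\lesssim1$, and $|\partial_\lambda^2\Delta|\lesssim n^{-2}$ on the discs of half the radius. For real $\lambda$ with $|\lambda-\lambda_n^\bullet|\le cnh_n$, Taylor's formula gives $|\Delta|/2\ge\cosh(h_n/2)$. The last formula in \eqref{eq:action} now yields $I_n\gtrsim nh_n^2$.
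\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contours}]
The statements on $r$ and $k$ follow from Lemma~\ref{lem:hill}(ii) for large $n$, and from compactness for the remaining $n$. By Lemma~\ref{lem:hill}(i), $D$ is uniformly bounded on $|\zeta|\le2$ and uniformly Lipschitz in $q$. It is therefore enough to prove the two lower bounds for $q=q_0$ and $|\zeta|=1$.

Suppose that one of them fails along a sequence of choices $(n,q_0,\nu,\nu')$. If $n$ is bounded, a subsequence converges to an admissible choice. The limiting circle meets the real axis only at interior points of bands. This contradicts the property of \eqref{eq:product} noted in Section~\ref{sec:prelim}.

If $n\to\infty$, then along a subsequence $\sqrt\nu-\pi n\to-\alpha$ and $\sqrt{\nu'}-\pi n\to\beta$, with $\alpha,\beta\in[\frac\pi3,\frac{2\pi}3]$, and
\[
D(\zeta)\to\pm2\cos\big(\tfrac12(\beta-\alpha)+\tfrac12(\alpha+\beta)\zeta\big)
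\]
locally uniformly. For this limit, $4-D^2\ne0$ on $|\zeta|=1$ and $D'^2/(4-D^2)=\frac14(\alpha+\beta)^2$. This is again a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:local}}\label{app:B}

We express the frequencies through the quasi-energy of finite-gap theory \cite{DMN}, regarded as a function on the slit plane. The residue calculation in Step 3 is classical, and a related one underlies the formulas of \cite{KM}.

Replace $q$ and $\tilde q$ by $\Phi^{-1}\Pi_g\Phi(q)$ and $\Phi^{-1}\Pi_g\Phi(\tilde q)$, which lie in $\K^*$. By Lemma~\ref{lem:hill}(iii), the series $\sum h_m^2$ is bounded and has uniformly small tails on $\K^*$. Since $\omega_n$ and $h_m$ are continuous, both sides of the claimed inequality converge as $g\to\infty$. So we may assume that $h_m=\tilde h_m=0$ for $m>g$, where $g\ge n$, provided that our constants do not depend on $g$. Put $h_{-m}=h_m$ and $h_0=0$, and let $h^*$ bound all heights on $\K^*$. All indices now range over $[-g,g]$.

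\smallskip
\textit{Step 1: one slit.} Let $Q=\{|\re z|<1,\ |\im z|<h^*+1\}$. Let $\mathcal B$ be the real Banach space of bounded holomorphic functions on $Q$ that are real on the real axis, with the supremum norm $|\cdot|_Q$. For $f\in\mathcal B$ and $0\le h\le h^*$ define
\begin{align*}
\mu_hf&=\frac1{2\pi}\int_0^{2\pi}f(ih\sin\varphi)\,\d\varphi,\\
T_hf(z)&=\frac1{2\pi}\int_0^{2\pi}\Big(1-\frac{(1+h^2z^{-2})^{1/2}}{1+h^2z^{-2}\sin^2\varphi}\Big)f(ih\sin\varphi)\,\d\varphi .
\end{align*}
Then $T_0=0$. For $h>0$ write $z=\frac h2(\zeta^{-1}-\zeta)$ with $|\zeta|<1$. The kernel then equals $-2\sum_{j\ge1}\zeta^{2j}\cos2j\varphi$. We may expand $\re f(ih\sin\varphi)=\sum_{j\ge0}a_j\cos2j\varphi$, with exponentially decaying coefficients. This gives $\mu_hf=a_0$ and $T_hf=-\sum_{j\ge1}a_j\zeta^{2j}$. Thus $T_hf$ is even, bounded and holomorphic outside $i[-h,h]$, real on the real axis, and $O(z^{-2})$ at infinity. It is continuous up to each side of the slit, where
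\begin{equation}\label{eq:slit}
\re(f+T_hf)=\mu_hf.
\end{equation}

For $|\re z|\ge2$, both integrals are even holomorphic functions of $h$ within distance $\frac12$ of $[-h^*,h^*]$. They are bounded there by $|f|_Q$ and $C|z|^{-2}|f|_Q$, respectively. Their $h$-derivatives vanish at $h=0$, so Cauchy's estimate for the second derivatives gives
\begin{equation}\label{eq:lipschitz}
|\mu_hf-\mu_{\tilde h}f|+|z|^2|T_hf(z)-T_{\tilde h}f(z)|\lesssim|h^2-\tilde h^2|\,|f|_Q\qquad(|\re z|\ge2).
\end{equation}

\textit{Step 2: all slits.} For $f=(f_n)\in\mathcal B^{2g+1}$ put
\[
(Kf)_n(z)=\sum_{m\ne n}T_{h_m}f_m(z+\pi n-\pi m),\qquad W(p)=\sum_mT_{h_m}f_m(p-\pi m).
\]
Since $\pi-1>2$, the operator $K$ is compact by Montel's theorem, and \eqref{eq:lipschitz} gives
\begin{equation}\label{eq:K}
|(Kf)_n|_Q\lesssim\sum_m\frac{h_m^2\,|f_m|_Q}{(1+|n-m|)^2}.
\end{equation}
Call a positive sequence $w$ a weight if $w_m\le(1+|n-m|)^2w_n$ for all $m,n$, and let $|f|_w=\max_n|f_n|_Q/w_n$. We claim that $1-K$ is invertible and that, uniformly in $g$ and in the weight,
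\begin{equation}\label{eq:inverse}
|(1-K)^{-1}b|_w\lesssim|b|_w.
\end{equation}

First let $w\equiv1$, and suppose that $f=b+Kf$ with $|b_n|_Q\le1$. Then $b_n(z)+W(\pi n+z)=f_n(z)+T_{h_n}f_n(z)$. By \eqref{eq:slit},
\begin{equation}\label{eq:boundary}
\re W(\pi n+iy)=\mu_{h_n}f_n-\re b_n(iy)\qquad\text{on both sides of }\Sigma_n.
\end{equation}
The right side is even in $y$, so it ranges over an interval of length $O(h_n^2)$. Unless $W=0$, the image under $W$ of the slit Riemann sphere is a bounded domain that contains $0=W(\infty)$. Its boundary consists of boundary values of $W$ on the slits. Every vertical line that meets this domain also meets its boundary. The range of $\re W$ is therefore an interval that contains $0$ and has length $O(\sum h_n^2)$. Thus $|\re W|\lesssim1$.

Let $Q'=\{|\re z|\le2,\ |\im z|\le h^*+2\}$. The curve $\pi n+\partial Q'$ has distance at least $1$ from all slits, so $W'$ is bounded on it. As $W(\pi n+2)$ is real, $W$ is bounded on it as well. Since $T_{h_n}f_n$ vanishes at infinity, Cauchy's formula gives
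\[
(Kf)_n(z)=\frac1{2\pi i}\oint_{\partial Q'}\frac{W(\pi n+\xi)}{\xi-z}\,\d\xi=O(1)\qquad(z\in Q).
\]
Hence $|f_n|_Q\lesssim1$. By the Fredholm alternative, this proves the invertibility and \eqref{eq:inverse} for $w\equiv1$.

For a general weight, write $K=K'+K''$, where $K'$ contains the terms with $|m|\le m_0$. As in \eqref{eq:K}, the norm of $K''$ is $O(\sum_{|m|>m_0}h_m^2)$ for every weight. Fix $m_0$, depending only on $\K$, so that this norm is at most $\frac12$. Let $|b|_w\le1$, $f=(1-K)^{-1}b$ and $f^1=(1-K'')^{-1}b$. Then $|f^1|_w\le2$ and $f-f^1=(1-K)^{-1}K'f^1$. We have $w_m\sim w_0$ for $|m|\le m_0$, so all components of $K'f^1$ are $O(w_0)$. The case $w\equiv1$ now gives $|f_m|_Q\lesssim w_m$ for $|m|\le m_0$. Hence $|K'f|_w\lesssim1$, and \eqref{eq:inverse} follows from $f=(1-K'')^{-1}(b+K'f)$.

\smallskip
\textit{Step 3: the frequencies.} Take $b_n(z)=12\pi nz^2$ and $f=(1-K)^{-1}b$. We claim that
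\begin{equation}\label{eq:omega}
\omega_n=(2\pi n)^3+2\mu_{h_n}f_n\qquad(1\le n\le g).
\end{equation}
Both sides are continuous in $(z_1,\dots,z_g)$, so we may assume that the first $g$ gaps are nondegenerate. By uniqueness, $f_{-n}(z)=-f_n(-z)$. Thus $\Omega(p)=4p^3+W(p)$ is odd and real on the real axis. By \eqref{eq:boundary}, its real part on $\Sigma_n$ is the constant $\Omega_n=4\pi^3n^3+\mu_{h_n}f_n$.

Fix $x$ and consider
\[
\Psi(\lambda)=\Omega(p(\lambda))\,\partial_x\nabla p(\lambda)=-\frac{\Omega(p(\lambda))}{2\sin p(\lambda)}\,\partial_x\nabla\Delta(\lambda).
\]
This function extends holomorphically across $G_0$, because $\Omega(p)/\sin p$ is even and regular at $0$. It is regular at each degenerate gap, because there $\sin p$ has a simple zero, the monodromy matrix is $\pm\mathrm{Id}$, and so $\nabla\Delta=0$. On the circles $|\lambda|^{1/2}=\pi(j+\frac12)$ it grows at most polynomially, by the standard asymptotics for smooth potentials. So it has at most a pole at infinity.

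We read off its Laurent series on the upper side of the negative axis. There $\lambda=k^2$ with $k\to i\infty$, and $\nabla p$ is $i$ times the diagonal Green's function. The classical expansions for a smooth potential with zero mean \cite{DMN,KP} are
\[
p=k+O(k^{-3}),\qquad\nabla p=-\frac1{2k}-\frac q{4k^3}-\frac{3q^2-q''}{16k^5}+O(k^{-7}),
\]
and the second may be differentiated in $x$. Therefore $\Psi=-q'-V/(4\lambda)+O(\lambda^{-2})$, where $V=-q'''+6qq'$.

The function $(\Omega(p)-\Omega_n)/\sin p$ has equal boundary values on the two sides of $G_n$, and at most inverse square root singularities at the ends. By \eqref{eq:action},
\[
\oint_{\Gamma_n}\Psi\,\d\lambda=\Omega_n\oint_{\Gamma_n}\partial_x\nabla p\,\d\lambda=-i\pi\Omega_n\,\partial_x\nabla I_n.
\]
The sum of these integrals over $1\le n\le g$ equals the integral over a large circle, which is $-i\pi V/2$. Thus $V=\sum2\Omega_n\partial_x\nabla I_n$. On the other hand, $V=\sum\omega_n\partial_x\nabla I_n$, and these $g$ vector fields are linearly independent by Theorem~\ref{thm:birkhoff}(ii). This proves \eqref{eq:omega}.

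\smallskip
\textit{Step 4: comparison.} Let $\wt K$ and $\tilde f$ belong to $\tilde q$. Applying \eqref{eq:inverse} with the weight $1+|n|$ gives $|\tilde f_m|_Q\lesssim1+|m|$. Put
\[
w_n=\sum_{|m|\le g}\frac{|m|\,|h_m^2-\tilde h_m^2|}{(1+|n-m|)^2}.
\]
If all heights agree, the lemma follows from \eqref{eq:omega}. Otherwise $w$ is a weight, and $|(K-\wt K)\tilde f|_w\lesssim1$ by \eqref{eq:lipschitz}. Since $f-\tilde f=(1-K)^{-1}(K-\wt K)\tilde f$, estimate \eqref{eq:inverse} gives $|f_n-\tilde f_n|_Q\lesssim w_n$. By \eqref{eq:omega} and \eqref{eq:lipschitz},
\[
|\omega_n(q)-\omega_n(\tilde q)|\lesssim|f_n-\tilde f_n|_Q+n\,|h_n^2-\tilde h_n^2|\lesssim w_n.
\]
For $n\ge1$, the terms of $w_n$ with $m<0$ are bounded by those with $m>0$. This completes the proof. \qed

\end{document}
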